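\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dF}{d_{\mathcal{F}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\begin{document}

\title[Foliations deform smoothly into contact structures]{Foliations in dimensions five and higher deform smoothly into contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth cooriented codimension one foliation of a closed manifold of dimension at least five can be $C^\infty$-deformed into a contact structure if and only if its tangent bundle admits a complex structure. Moreover, every overtwisted contact structure on such a manifold is a $C^\infty$-deformation of every foliation homotopic to it.
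\end{abstract}

\maketitle

\section{Introduction}

Eliashberg and Thurston \cite{ET} showed that an oriented $C^2$-foliation of a closed oriented 3--manifold is a $C^0$-limit of contact structures, unless it is the product foliation of $S^2\times S^1$. They also considered a much stronger relation. A contact structure $\xi$ is a \emph{$C^\infty$-deformation} of a foliation $\F$ if there are hyperplane fields $\xi_t$, defined by 1--forms that are smooth on $M\times[0,1]$, such that $\xi_0=T\F$, $\xi_1=\xi$, and $\xi_t$ is contact for all $t>0$. Mori \cite{Mori02} and Etnyre \cite{Etnyre} proved that every contact structure on a closed oriented 3--manifold arises in this way from some foliation.

Which foliations of higher dimensional manifolds can be deformed into contact structures? Since a contact structure is a symplectic vector bundle, $T\F$ must admit a complex structure. We show that there is no other obstruction.

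\begin{thm}\label{main}
Let $\F$ be a smooth cooriented codimension one foliation of a closed connected manifold $M$ of dimension $2n+1\geq5$. Then $\F$ can be $C^\infty$-deformed into a contact structure if and only if $T\F$ admits a complex structure. Moreover, given a nondegenerate 2--form $\omega$ on $T\F$, the contact structures in the deformation can be chosen overtwisted and homotopic to $(T\F,\omega)$ as almost contact structures.
\end{thm}

For overtwisted contact structures this gives the theorem of Mori and Etnyre in all dimensions, with a free choice of the foliation.

\begin{thm}\label{ot}
An overtwisted contact structure $\xi$ on a closed connected manifold of dimension at least five is a $C^\infty$-deformation of every smooth foliation whose tangent bundle is homotopic to $\xi$ as a cooriented hyperplane field. In particular, $\xi$ is a $C^\infty$-deformation of a foliation all of whose leaves are dense.
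\end{thm}

We do not know whether the same holds for tight contact structures.

The closest earlier result is due to Bertelson and Meigniez \cite{BM}. They deform taut foliations with enough holonomy into contact structures on compact manifolds with non-empty boundary, and they note that their construction does not seem to reach closed manifolds. On closed manifolds, families of examples were given by Mori \cite{Mori09} and by Gironella and Toussaint \cite{GT}. Cardona and Gironella \cite{CG} and Gironella and Yu \cite{GY} study stricter notions of approximation, which also control the conformal symplectic structures. We compare with these in the last section.

The deformations in \cite{BM} are linear and come from Liouville forms on the leaves. Such forms do not exist in general, for instance when $\F$ is a fibration. We construct a form that is Liouville outside finitely many holes, all invariant under a torus and of controlled shape. Each hole is then joined to an exact Lagrangian torus, placed in the leaves beforehand, and filled by a torus invariant contact structure. This structure is far from the foliation, but Lemma~\ref{flatten} moves it $C^\infty$-close to the foliation by an isotopy. That lemma is what makes a smooth deformation possible.

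Several ideas are borrowed. The reduction to universal holes, and their filling by conjugating a Hamiltonian, are modeled on Borman, Eliashberg and Murphy \cite{BEM}. Extending holes along transversals goes back to Thurston \cite{Thurston}, torus invariant contact forms to Lutz \cite{Lutz}, and the rescaling of even contact forms is as in \cite{BM}.

\section{Leafwise Liouville forms and contact structures}

Let $M$, $\F$ and $\omega$ be as in Theorem~\ref{main}, and orient the leaves by $\omega^n$. Nondegenerate forms will always be positive for this orientation. A \emph{transverse coordinate} is a local function $z$ such that $dz$ defines $\F$ and its coorientation. It trivializes $TM/T\F$, and two such trivializations differ by a locally leafwise constant factor. Hence the exterior derivative along the leaves, $\dF$, is defined on leafwise forms with values in $TM/T\F$. All leafwise forms below take values in this bundle. In a foliated chart they are ordinary forms depending on the parameter $z$. We write $\lambda\equiv\lambda'$ if $\lambda-\lambda'$ is $\dF$-exact, and call a leafwise 1--form $\lambda$ \emph{Liouville} where $\dF\lambda$ is nondegenerate.

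Let $\alpha$ define $\F$, with $d\alpha=\eta\wedge\alpha$. If we trivialize $TM/T\F$ by $\alpha$ and extend $\lambda$ to a 1--form on $M$, then $\dF\lambda$ is the restriction of $d\lambda-\eta\wedge\lambda$, and
\begin{equation}\label{linear}
(\alpha+t\lambda)\wedge\bigl(d(\alpha+t\lambda)\bigr)^n=t^n(\alpha+t\lambda)\wedge(d\lambda-\eta\wedge\lambda)^n.
\end{equation}
So $\alpha+t\lambda$ is contact, for small $t>0$, on any compact set where $\lambda$ is Liouville.

An almost contact structure is represented by a 1--form $\gamma$ and a 2--form $\Omega$ with $\gamma\wedge\Omega^n>0$. We use two facts about overtwisted contact structures.

\begin{thm}[\cite{Eliashberg,BEM}]\label{bem}
Every almost contact structure on a closed connected manifold is homotopic to an overtwisted contact structure, which is unique up to isotopy.
\end{thm}

\begin{thm}[{\cite[Section 3]{CMP}}]\label{cmp}
If $(Y,\ker\alpha_Y)$ is closed and overtwisted, then $\alpha_Y+\frac12(x\,dy-y\,dx)$ defines an overtwisted contact structure on $Y\times D^2(R)$ for all large $R$.
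\end{thm}

We also use Gromov's theorem that an open ample first order differential relation satisfies the $h$-principle, relative to any closed set near which the formal solution is holonomic \cite{Gromov,EM}. Finally, two elementary devices will recur.

\begin{enumerate}
\item[(E1)] Let $P_\epsilon$, $0<\epsilon\leq1$, be a smooth family of tensors on a compact manifold. There is a smooth function $t(\epsilon)>0$ such that $t$ and $tP_\epsilon$ extend smoothly by zero to $\epsilon=0$. Indeed, take a locally finite partition of unity on $(0,1]$ and sum it with positive coefficients that decrease fast enough.
\item[(E2)] Let $Q$ be a compact manifold with corners, and let $m,m'$ be functions on $Q\times[0,1]$ that agree for $s=0,1$, where $s$ is the last coordinate. Suppose both have positive $s$-derivative outside a compact subset $K$ of the interior. Then $m'$ can be changed away from $K$, keeping this property, so that it agrees with $m$ near the boundary. Near $\partial Q$ one takes a convex combination with coefficients independent of $s$, and near $s=0,1$ one rounds a corner. Concatenations of such functions are smoothed in the same way.
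\end{enumerate}

\section{Torus invariant contact forms}\label{torus}

Let $U$ be an $(n+1)$--manifold, $\kappa$ a 1--form on $U$, and $p\colon U\to\R^n$ a map. On $T^n\times U$ consider $\gamma=\kappa+t\,p\cdot d\theta$. Every nonzero term of $\gamma\wedge(d\gamma)^n$ contains each $d\theta_j$ exactly once, so this form is homogeneous of degree $n$ in $t$. Thus
\begin{equation}\label{homog}
\text{if $\kappa+p\cdot d\theta$ is contact, then $\kappa+t\,p\cdot d\theta$ is contact for all $t>0$.}
\end{equation}
We may therefore apply a very large diffeomorphism of $U$ in order to simplify $\kappa$, and afterwards scale away its effect on $p$. The next lemma supplies the diffeomorphism.

\begin{lem}\label{flatten}
Let $X\subset\R^n$ be an open box, $n\geq2$, and let $J$ be an open interval with coordinate $z$. Let $\sigma$ be a compactly supported 1--form on $X$, and $\chi\geq0$ a compactly supported function on $J$. Then on $X\times J$ there are
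\begin{itemize}
\item 1--forms $\kappa_\epsilon$, smooth in $\epsilon\in[0,1]$, with $\kappa_0=dz$, and
\item diffeomorphisms $\Psi_\epsilon$ and functions $F_\epsilon>0$, smooth in $\epsilon\in(0,1]$,
\end{itemize}
such that $F_\epsilon^{-1}\Psi_\epsilon^*\kappa_\epsilon\to dz+\chi\sigma$ in the $C^1$-topology as $\epsilon\to0$. Outside a fixed compact set, $\kappa_\epsilon=dz$, $F_\epsilon=1$ and $\Psi_\epsilon$ is the identity, and $\Psi_\epsilon$ is isotopic to the identity with support in this set.
\end{lem}

\begin{proof}
Let $J_1\subset J$ be a compact interval containing $\supp\chi$ in its interior. Choose a compactly supported function $\chi_1$ equal to $1$ on $J_1$, and a function $\chi_2\geq0$ of integral $1$ supported in $J_1\setminus\supp\chi$. Let $\phi$ be the diffeomorphism of $J$ supported in $J_1$ with
\[
\phi'=\frac{\epsilon}{\chi+\epsilon}+b_\epsilon\chi_2,\qquad b_\epsilon=\int_J\frac{\chi}{\chi+\epsilon}\,dz.
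\]
The numbers $b_\epsilon$ are bounded, so
\begin{equation}\label{squeeze}
\frac{\epsilon\chi_1}{\phi'}=\chi+\frac{\epsilon\chi_1}{1+b_\epsilon\chi_2}\longrightarrow\chi\quad\text{in }C^\infty.
\end{equation}

Embed $S^1\times\{x\in\R^{n-1}:|x|<5\}$ in $X$ so that $\supp\sigma$ lies in $\{|x|<1\}$. To do so, take any such solid torus and enlarge a small ball in it by an isotopy of $X$. Let $\vartheta$ be the angle on $S^1$. Choose functions $a,a_1,a_2$ of $|x|$ with values in $[0,1]$ as follows: $a$ is supported in $(2,5)$ and equals $1$ on $[3,4]$; $a_1$ equals $1$ on $[0,3]$ and $0$ on $[4,5)$; and $a_2$ equals $0$ on $[0,1]$ and $1$ on $[2,5)$. For a number $\epsilon'>0$ to be chosen, put $Z=z+a_1(\phi(z)-z)$ and
\[
\kappa_\epsilon=dz+\chi_1(\epsilon\sigma+\epsilon'a\,d\vartheta),\qquad
\Psi_\epsilon(\vartheta,x,z)=\Bigl(\vartheta+a_2\frac{z-Z}{\epsilon'},\,x,\,Z\Bigr).
\]
Since $\partial_zZ>0$, the map $\Psi_\epsilon$ is a diffeomorphism. It is supported in $\{|x|\leq4\}\times J_1$, and scaling $a_1$ to zero isotopes it to the identity. It preserves $\chi_1$, and it preserves $\sigma$ because $a_2=0$ on $\supp\sigma$. Also $a_2=1$ on $\supp a$, and $\chi_1=1$ on the support of $z-Z$. Hence
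\[
\Psi_\epsilon^*\kappa_\epsilon=(1-a)\,dZ+a\,dz+\chi_1(\epsilon\sigma+\epsilon'a\,d\vartheta).
\]
Where $a\neq1$ the function $a_1$ is locally constant, so $dZ=\partial_zZ\,dz$ there. Put $F_\epsilon=(1-a)\partial_zZ+a$. This function equals $\phi'$ on $\supp\sigma$, and so
\[
F_\epsilon^{-1}\Psi_\epsilon^*\kappa_\epsilon=dz+\frac{\epsilon\chi_1}{\phi'}\,\sigma+\epsilon'\,\frac{a\chi_1}{F_\epsilon}\,d\vartheta.
\]
As $F_\epsilon$ does not depend on $\epsilon'$, by (E1) we can choose $\epsilon'=\epsilon'(\epsilon)$, smooth and vanishing at $\epsilon=0$, so that the last term tends to zero. Now use \eqref{squeeze}.
\end{proof}

We use action-angle coordinates $\sqrt{2I_j}\,e^{i\theta_j}$ on $\C^{n-1}$, and $\sqrt{2u}\,e^{i\theta_n}$ on a further factor $\C$. Set
\[
\mu=\sum_{j<n}I_j\,d\theta_j,\qquad r=I_1+\dots+I_{n-1},\qquad \hat I=I/r.
\]
When all $I_j$ are positive, $\hat I$ lies in the open $(n-2)$--simplex $\Delta$, which is a point if $n=2$. We give the half plane $\{(r,z):r>0\}$ the area form $d\ell\wedge dz$, where $\ell=1/r$. Note that a horizontal strip reaching the axis $r=0$ has infinite area.

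\begin{defn}\label{band}
Let $D$ be a closed disk in this half plane and $\Phi\subset\Delta$ a closed ball. A \emph{band} is the manifold $T^n\times D\times\Phi\times[0,1]$, foliated by the level sets of $z$, with a form
\[
\lambda=\mu+r\,m\,d\theta_n,\qquad m=m(r,z,\hat I,s).
\]
Writing $m_0,m_1$ for the values of $m$ at $s=0,1$, we require that there be constants $c,C$, a compact set $\Phi_0\subset\Int\Phi$, and closed disks $D_1,D_2\subset\Int D$ of equal area such that
\begin{enumerate}
\item[(B1)] $\partial_sm>0$ outside a compact subset of the interior;
\item[(B2)] $m_0<c$ everywhere, and $m_1>c$ outside $D_1\times\Phi_0$;
\item[(B3)] $m_0<-C$ on $D_2\times\Phi$, and $m_1>-C$ on $D_1\times\Phi$.
\end{enumerate}
\end{defn}

We orient the leaves of a band so that $\lambda$ is Liouville exactly where $\partial_sm>0$. Over $D_1$ we may have $m_1<m_0$. The idea is to correct this by bringing in the very negative values that $m_0$ takes on $D_2$.

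\begin{prop}\label{fill}
On a band there are 1--forms $\kappa_\epsilon$, smooth in $\epsilon\in[0,\epsilon_0]$ with $\kappa_0=dz$, and 1--forms $\lambda_\epsilon$, smooth in $\epsilon\in(0,\epsilon_0]$, such that $\kappa_\epsilon+t\lambda_\epsilon$ is a positive contact form for all $\epsilon,t>0$. On a fixed neighborhood of the boundary, $\kappa_\epsilon=dz$ and $\lambda_\epsilon=\lambda$.

As an almost contact structure, $\kappa_\epsilon+t\lambda_\epsilon$ is homotopic to $(dz,\,d\lambda+\psi\,ds\wedge d\theta_n)$, where $\psi\geq0$ is supported in the interior and is large on a large compact set. Near the boundary the homotopy is $(dz+\tau t\lambda,\,d\lambda)$, $\tau\in[0,1]$.
\end{prop}

\begin{proof}
For functions $h,m'$ on $D\times\Phi\times[0,1]$, consider
\[
\gamma=dz+rh\,ds+\lambda',\qquad \lambda'=\mu+r\,m'\,d\theta_n.
\]
Dividing by $r$ gives
\[
\gamma/r=d\theta_1+\ell\,dz+h\,ds+\sum_{1<j<n}\hat I_j\,d(\theta_j-\theta_1)+m'\,d\theta_n.
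\]
So $\gamma$ is contact if and only if $d(\ell\,dz+h\,ds)\wedge dm'\neq0$ for each fixed $\hat I$. Computing this 3--form, we find that $\gamma$ is positive contact if and only if
\begin{equation}\label{contact}
\partial_sm'+V_h\,m'>0,\qquad\text{where } V_h=(\partial_zh)\,\partial_\ell-(\partial_\ell h)\,\partial_z.
\end{equation}
For fixed $\hat I$ and $s$, $V_h$ is the Hamiltonian vector field of $h$ on $D$.

Since $D_1$ and $D_2$ have equal area, a Hamiltonian isotopy supported in $\Int D$ takes $D_2$ to $D_1$. Multiply its Hamiltonian by a function of $\hat I$ that equals $1$ on $\Phi_0$ and is supported in $\Int\Phi$. The time one map $\Theta$ of the resulting flow on $D\times\Phi$ satisfies
\begin{equation}\label{order}
m_0\circ\Theta^{-1}<m_1.
\end{equation}
This follows from (B3) on $D_1\times\Phi_0$, and from (B2) elsewhere.

Call a Hamiltonian \emph{split} if it has the form $\chi(z)h'(\ell,\hat I)$ with $\chi\geq0$, and is compactly supported in an open coordinate box inside $D\times\Phi$. Any function supported in the interior is a $C^2$-limit of finite sums of split ones: mollify in $z$, pass to Riemann sums, and use a partition of unity in $(\ell,\hat I)$. By the Trotter product formula, $\Theta$ is then a uniform limit of finite compositions of time one maps of split Hamiltonians. Condition \eqref{order} is open in the uniform topology, so we may assume that $\Theta$ is such a composition, with Hamiltonians $h_1,\dots,h_k$.

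Choose disjoint open intervals $S_1<\dots<S_{k+1}$ in $(0,1)$. Let $h=\sum_{i\leq k}\beta_i(s)h_i$, where $\beta_i$ is a bump function of integral $1$ supported in $S_i$, and let $\Theta_s$ be the flow of $V_h$. Let $\beta$ increase from $0$ to $1$ within $S_{k+1}$. For small $\nu>0$,
\[
m'=m_0\circ\Theta_s^{-1}+\nu s+\beta(s)\bigl(m_1-m_0\circ\Theta^{-1}-\nu\bigr)
\]
satisfies \eqref{contact} and has the same end values as $m$. By (B1) and (E2) we may change it, away from $\supp h$, so that $m'=m$ near the boundary.

We now have a contact form $\kappa+\lambda'$, with $\kappa=dz+rh\,ds$, and $\kappa-dz$ is supported in $k$ disjoint boxes. In each box $\kappa$ has the form treated in Lemma~\ref{flatten}, with $(\ell,\hat I,s)$ as the coordinates on $X$. Apply the lemma in each box and put $\lambda_\epsilon=(\Psi_\epsilon^{-1})^*(F_\epsilon\lambda')$. Then
\[
\Psi_\epsilon^*(\kappa_\epsilon+t\lambda_\epsilon)=F_\epsilon\bigl(F_\epsilon^{-1}\Psi_\epsilon^*\kappa_\epsilon+t\lambda'\bigr).
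\]
For $t=1$ and small $\epsilon$ the form in parentheses is $C^1$-close to $\kappa+\lambda'$, hence contact. By \eqref{homog} it is contact for all $t>0$. The same argument shows that $\kappa_\epsilon+t\lambda_\epsilon$ is homotopic to $\kappa+t\lambda'$ through contact forms, relative to the boundary.

Finally, put $\lambda^\tau=(1-\tau)\lambda+\tau\lambda'$ and
\[
\gamma^\tau=dz+\tau(rh\,ds+t\lambda^\tau),\qquad
\Omega^\tau=d\lambda^\tau+\tau t^{-1}d(rh)\wedge ds+\psi\,ds\wedge d\theta_n.
\]
The form $\gamma^\tau\wedge(\Omega^\tau)^n$ is affine in $\psi$, with positive coefficient $n\,dz\wedge d\mu^{n-1}\wedge ds\wedge d\theta_n$. Near the boundary it is already positive for $\psi=0$. For suitable $\psi$ it is therefore positive everywhere, for all $\tau$. At $\tau=1$ we can let $\psi$ decrease to zero, which completes the homotopy.
\end{proof}

\section{Liouville forms with holes}\label{holes}

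\begin{defn}\label{hole}
Let $c>0$ and let $\Phi_0\subset\Delta$ be compact. A \emph{hole of type $(c,\Phi_0)$} for a leafwise 1--form $\lambda$ is a foliated chart
\[
H=\{r\leq R,\ u\leq2cR\}\times J\subset\C^n\times\R,
\]
for some $R>0$ and some compact interval $J$, on which
\[
\lambda\equiv\mu+\bigl(u-\beta(u)\,g(I,z)\bigr)\,d\theta_n.
\]
Here $\beta=0$ for $u\leq cR$, $\beta=1$ near $u=2cR$, and $g$ has compact support in $\{0<r<R,\ \hat I\in\Phi_0\}\times\Int J$.
\end{defn}

No bound is imposed on $g$. What matters in the next proposition is that the type of the holes is known in advance.

\begin{prop}\label{exist}
There are $c$ and $\Phi_0$, depending only on $n$, with the following property. Let $A\subset M$ be compact, and let $\lambda_0$ be a leafwise 1--form near $A$ with $\dF\lambda_0=\omega$. Then there are a leafwise 1--form $\lambda$ on $M$, and finitely many disjoint holes of type $(c,\Phi_0)$ in $M\setminus A$, such that:
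\begin{enumerate}
\item $\lambda\equiv\lambda_0$ near $A$;
\item $\lambda$ is Liouville outside the holes;
\item $\omega$ is homotopic through nondegenerate forms to $\dF\lambda+\psi\,du\wedge d\theta_n$, where $\psi\geq0$ is supported in the holes and is large where $\lambda$ is not Liouville.
\end{enumerate}
\end{prop}

\begin{proof}
We simplify the set where $\lambda$ fails to be Liouville in five steps, and check (3) at the end.

\step{Step 1. An even contact form.}
Extend $\lambda_0$ to $M$. Choose a generic section $f$ of $TM/T\F$, so that the zero set $Z$ of $\dF f$ is a closed 1--manifold. We can change $\lambda_0$ away from $A$ so that $\dF\lambda_0=\omega$ at the points of $Z$. Indeed, if $Z$ is locally $\{x_1=\dots=x_{2n}=0\}$, then along $Z$ any extension of $\omega-\dF\lambda_0$ to $TM$ has the form $\sum dx_i\wedge\tau_i$, and we add $\sum x_i\tau_i$ to $\lambda_0$. These corrections vanish on $Z$, so they can be patched by a partition of unity.

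After a homotopy of $\omega$, we have $\omega=\dF\lambda_0$ near the closure of a neighborhood $V$ of $A\cup Z$. Let $A_1\subset V$ be a compact neighborhood of $A\cup Z$. For large $C$, the form $\lambda_1=\lambda_0+C\,\dF f$ has no zeros outside $A_1$. So on $M\setminus A_1$ the pair $(\lambda_1,\omega)$ is a formal solution of the relation
\begin{equation}\label{even}
\lambda\wedge(\dF\lambda)^{n-1}\neq0,
\end{equation}
and it is holonomic near $\overline V\setminus A_1$.

This relation is ample, as in McDuff's $h$-principle for even contact structures \cite{McDuff}. In a principal subspace, $\dF\lambda$ ranges over the forms $\Omega+\nu\wedge\sigma$, with $\Omega$, $\nu$ and the value of $\lambda$ fixed and the covector $\sigma$ arbitrary. The left side of \eqref{even} is then an affine function of $\sigma$. Its linear part is the wedge product with a fixed $(2n-2)$--form on a $2n$--dimensional space, which has even rank. Thus the zero set is empty, is everything, or is an affine subspace of codimension at least two. By convex integration we obtain a form $\lambda$ that equals $\lambda_1$ near $\overline V$ and satisfies \eqref{even} on $M\setminus A_1$.

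\step{Step 2. Rescaling.}
Fix a leafwise volume form $\mathrm{vol}$, and define a leafwise vector field $X$ on $M\setminus A_1$ by $\iota_X\mathrm{vol}=\lambda\wedge(\dF\lambda)^{n-1}$. For a function $f$,
\begin{equation}\label{rescale}
\bigl(\dF(e^f\lambda)\bigr)^n=e^{nf}\bigl((\dF\lambda)^n+n\,(Xf)\,\mathrm{vol}\bigr).
\end{equation}
In each leaf, $\ker\lambda$ descends to a contact structure on the local orbit space of $X$. By Darboux's theorem with the parameter $z$, every point of $M\setminus A_1$ lies in a \emph{flow box} $Q\times[0,1]$. Here $Q$ is a compact box with coordinates $(x,y,w,z)\in\R^{n-1}\times\R^{n-1}\times\R\times\R$, the field $X$ is a positive multiple of $\partial_s$, and
\begin{equation}\label{conformal}
\lambda=e^{G}(dw-y\cdot dx)
\end{equation}
for some function $G$. This form is Liouville exactly where $\partial_sG>0$.

We can cover $M\setminus V$ by the interiors of finitely many flow boxes whose top faces are disjoint. To see this, cover it by the lower halves of flow boxes and treat these in turn. An orbit segment in the upper half of the current box meets the top faces already chosen in finitely many points. So we may replace the box by finitely many narrower ones, ending at distinct levels in the upper half, whose top faces miss the earlier ones.

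Choose disjoint thin layers below the top faces, so thin that the parts of the boxes beneath them still cover $M\setminus V$. In each box take a compactly supported function $f_i$ with $Xf_i\geq0$ outside a compact subset of the interior of its layer, and with $Xf_i>0$ on a large compact set beneath the layer. By \eqref{rescale}, for large $C$ the form $e^{C\sum f_i}\lambda$ is Liouville outside a compact subset of the interior of the layers. We rename this form $\lambda$. The layers are disjoint flow boxes, and we treat them separately.

\step{Step 3. Vertical boxes.}
A \emph{vertical box} is a foliated chart $O\times[0,1]$, with $O$ open in $\C^{n-1}\times\R\times\R$ and coordinates $(\zeta,w,z,s)$, on which
\[
\lambda\equiv\mu+S\,dw,
\]
and $\partial_sS>0$ outside a compact subset of the interior. This form is Liouville exactly where $\partial_sS>0$. We claim that $G$ in \eqref{conformal} can be changed, inside a layer $Q\times[0,1]$, so that $\lambda$ is Liouville outside finitely many disjoint vertical boxes.

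Let $G_0,G_1$ be the end values of $G$. Choose $g\geq0$, supported in $\Int Q$, with $G_0-g<G_1$. Let $L=1+\max|\partial_yG_0|+\max|\partial_yg|$, and take $\delta<1/(60L)$ small. Choose a finite partition of unity $\{\chi_i\}$ on $\supp g$, with $\chi_i$ supported in $U_i\times\{|y-y_i|<\delta\}$. Here $U_i$ is open in the $(x,w,z)$--space, and the closure of $U_i\times\{|y-y_i|\leq3\delta\}$ lies in $\Int Q$.

Pass from $G_0$ to $G_0-g$ by subtracting the functions $\chi_ig/k$ one at a time, running through the list $k$ times. Each subtraction takes place in the interior of its own $s$-interval. Add a small positive multiple of $s$ throughout, then increase to $G_1$, and apply (E2). If $k$ is large, then $|\partial_yG|\leq L$ during all the subtractions.

Consider one subtraction, of $\chi_ig/k$, and let $G_*(x,w,z)$ be the value of $G$ at $y=y_i$ at the start of its interval. For large $k$ we have $|G-G_*|<1/10$ on $U_i\times\{|y-y_i|\leq3\delta\}$ throughout the interval. Put
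\[
w'=w-y_i\cdot x,\qquad y'=e^G(y-y_i),\qquad S=e^G.
\]
Since $1+(y-y_i)\cdot\partial_yG>0$, the functions $(x,y',w',z,s)$ are coordinates, and the derivative of $S$ with respect to $s$ in these coordinates has the sign of $\partial_sG$. We have $\lambda=S\,dw'-y'\cdot dx\equiv\mu+S\,dw'$, with $\zeta=x+iy'$. The range of $y'$ contains the ball $|y'|<2\delta e^{G_*}$, and this ball contains the values of $y'$ on $\supp\chi_i$. So these balls form a vertical box, which contains all the non-Liouville points created by this subtraction. This proves the claim.

\step{Step 4. Folds.}
We first fix some data depending only on $n$. Let $\rho\geq0$ be a function of $(\zeta,w,z)\in\R^{2n}$, supported in $(-1,1)^{2n}$, whose translates $\rho_j$, $j\in\Z^{2n}$, sum to $1$. In this step and the next, the action-angle coordinates on $\C^{n-1}$ are centered at the point $-(2n+1)(1,\dots,1)$. Moving the center changes $\mu$ by an exact form. All $I_j$ are positive on the ball $\{|\zeta|\leq2n\}$, so we can fix $R$ and $\Phi_0$ such that this ball lies in the interior of $\{0<r<R,\ \hat I\in\Phi_0\}$.

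Let $\{|\zeta|\leq R_1\}$ contain the $3$--neighborhood of $\{r\leq R\}$, and put
\[
Q_0=\{|\zeta|\leq R_1,\ |w|\leq2,\ |z|\leq2\}.
\]
Let $\tilde\rho$ be a compactly supported function with values in $[0,1]$ that equals $1$ on $Q_0$, and let $\tilde\rho_j$ be its translates. Choose $a,b>0$ with
\begin{equation}\label{ab}
a\sum_j\tilde\rho_j<b/2,\qquad \sum_j\bigl(a|\nabla\tilde\rho_j|+b|\nabla\rho_j|\bigr)<1/2.
\end{equation}

For small $e>0$, we can embed the disk $E=\{u\leq3e\}\subset\C$ in the rectangle $\{|w|<2,\ 0<s<1\}$ with the following properties. First, $du\wedge d\theta_n=a\,ds\wedge dw$. Second, near the sector $\Sigma=\{|\theta_n|\leq1,\ 2e\leq u\leq3e\}$ we have $w=\theta_n$ and $as=u+\text{const}$, so that $\Sigma$ becomes a rectangle $[-1,1]\times[s_0,s_1]$. Third, $E\setminus\Sigma$ misses $[-1,1]\times[s_0,1]$. To construct the embedding, choose a smooth one of the right total area with the last two properties, and apply Moser's argument relative to $\Sigma$. Let $\beta_0(s)$ be $0$ near $[0,s_0]$ and $1$ near $[s_1,1]$. Finally put $c=e/R$.

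A \emph{fold} is a chart $Q_0\times[0,1]$ on which, up to a constant positive factor, $\lambda\equiv\mu+S\,dw$ with
\begin{equation}\label{fold}
S=f(\zeta,w,z)+as-b\,\beta_0(s)\rho,\qquad |\nabla_\zeta f|\leq1.
\end{equation}
We claim that in any vertical box, $S$ can be changed on a compact set so that $\partial_sS>0$ outside finitely many disjoint folds.

Let $S_0,S_1$ be the end values of $S$. Choose compact domains $K\subset\Int K'$ and $K'\subset O$ such that $\partial_sS>0$ outside $\Int K\times[0,1]$, and choose $B>0$ with $S_0-B<S_1$ on $K$. Introduce new coordinates by
\[
\zeta=\delta^2\zeta',\qquad w=\delta^3w',\qquad z=\delta^2z',\qquad S=\delta S'.
\]
They multiply $\mu+S\,dw$ by a constant. We work in the new coordinates and drop the primes on them. For small $\delta$, the function $S_0$ now has $\zeta$-gradient less than $1/2$ on $K'$.

For functions on $K'$, write $f\prec f'$ if they are the end values of a function on $K'\times[0,1]$ whose $s$-derivative is positive outside finitely many disjoint folds in the interior. This relation is transitive, and $f<f'$ implies $f\prec f'$. If $\supp\tilde\rho_j\subset\Int K'$ and $|\nabla_\zeta f|\leq1$ on $\supp\tilde\rho_j$, then
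\begin{equation}\label{move}
f\prec f+a\tilde\rho_j-b\rho_j+\nu\qquad\text{for every constant }\nu>0.
\end{equation}
Indeed, take the path $f+s\bigl(a\tilde\rho_j+\nu'(1-\tilde\rho_j)\bigr)-b\beta_0(s)\rho_j$ with $0<\nu'<\nu/2$, preceded and followed by increasing paths.

Let $L$ exceed the diameter of $\supp\tilde\rho$, and let $N=\lceil2B/(\delta b)\rceil$. For $0\leq k\leq N$, let $K_k$ be the closed $(N-k)L$--neighborhood of $K$. In the old coordinates $K_0$ lies within distance $O(N\delta^2)=O(\delta)$ of $K$, so $K_0\subset\Int K'$ for small $\delta$. For $k\geq1$ put
\[
e_k=\sum(a\tilde\rho_j-b\rho_j),
\]
where the sum is over those $j$ for which $\supp\rho_j$ meets $K_k$. Every term is supported in $\Int K_{k-1}$. By \eqref{ab}, $e_k<b/2$ everywhere and $e_k<-b/2$ on $K_k$. Choose a function $e_k'$, supported in $K_{k-1}$, with $e_k\leq e_k'\leq b/2$ and with $e_k'=-b/2$ on $K_k$. Let $f_k=e_1'+\dots+e_k'$ and $f_0=0$.

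The function $f_{k-1}$ is constant on $K_{k-1}$. So by \eqref{ab} we can add the terms of $e_k$ to $S_0+f_{k-1}$ one at a time, using \eqref{move}. This gives $S_0+f_{k-1}\prec S_0+f_k+\nu$, and hence $S_0\prec S_0+f_N+\nu$, for every $\nu>0$. Now $f_N=-Nb/2$ on $K$. At a point of $K_{k-1}\setminus K_k$ we have $f_N\leq-(k-1)b/2+b/2\leq b/2$. In the old units, therefore, $f_N\leq-B$ on $K$ and $f_N\leq\delta b/2$ everywhere. For small $\delta$ and $\nu$ it follows that $S_0+f_N+\nu<S_1$ on $K'$. Thus $S_0\prec S_1$, and (E2) proves the claim.

\step{Step 5. From a fold to a hole.}
Consider a fold \eqref{fold}. For each $z$, the kernel of $d\mu+df\wedge dw$ on the $(\zeta,w)$--space is spanned by $\partial_w+Y$, where $Y$ is a Hamiltonian vector field on $\C^{n-1}$ with $|Y|=|\nabla_\zeta f|\leq1$. Let $\phi_w$ be the flow of $Y$, starting at $w=0$. It is defined on $\{r\leq R\}$ for $|w|\leq2$, by the choice of $R_1$. The substitution $\zeta\mapsto\phi_w(\zeta)$ turns $d\mu+df\wedge dw$ into $d\mu$. After it,
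\[
\lambda\equiv\mu+\bigl(as-b\,\beta_0(s)\rho'\bigr)\,dw,
\]
where $\rho'(\zeta,w,z)=\rho(\phi_w(\zeta),w,z)$ is supported in $\{|\zeta|\leq2n,\ |w|<1,\ |z|<1\}$.

The non-Liouville points of the fold now lie in $\{r\leq R\}\times E\times[-2,2]$, and in fact over the sector $\Sigma$. On this set
\[
\lambda\equiv\mu+v\,d\theta_n,\qquad v=u-g_1,
\]
where $g_1=b\beta_0\rho'$ over $\Sigma$ and $g_1=0$ elsewhere. Near $u=3e$, the function $g_1$ equals a function $g_2(\zeta,\theta_n,z)$ independent of $u$. Choose $g=g(I,z)\geq g_2$ with compact support in $\{0<r<R,\ \hat I\in\Phi_0\}\times(-2,2)$. Let $\beta$ increase from $0$ to $1$ within $(e,2e)$, and let $\beta_1$ do so within $(2e,3e)$. Replace $v$ by
\[
v'=u-\beta(u)\,g+\beta_1(u)(g-g_2).
\]
This agrees with $v$ near the boundary, and $\partial_uv'>0$ for $u\geq2e$. The part $\{u\leq2e\}$ is a hole of type $(c,\Phi_0)$. The constant factor in the definition of a fold is absorbed by dilating $\C^n$, which does not change the type. All changes since Step 1 were made outside $A_1$, so (1) and (2) hold.

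\step{The homotopy class.}
Let $P=\ker\nu$ be a hyperplane in a tangent space of a leaf, and let $\Omega$ be a 2--form whose restriction to $P$ has rank $2n-2$. The 2--forms that agree with $\Omega$ on $P$ are the forms $\Omega+\sigma\wedge\nu$, and their top power is a non-constant affine function of $\sigma$. So the positive nondegenerate ones form a non-empty convex set.

Suppose $P$ is a field of such hyperplanes for $\dF\lambda$, defined on an open set $W$ containing all non-Liouville points. Call a nondegenerate form a \emph{completion} of $\lambda$ if it agrees with $\dF\lambda$ on $P$, and equals $\dF\lambda$ outside a compact subset of $W$. By convexity, the homotopy class of a completion is well defined. It does not change when $W$ shrinks, or along a homotopy of $\lambda$ that keeps the rank condition and keeps the non-Liouville points in a compact subset of $W$.

The same convexity, applied to the homotopy of formal solutions in Step 1, shows that $\omega$ is homotopic to a completion for $P=\ker\lambda$. The rescaling in Step 2 preserves this. In the layers, $\dF\lambda+\psi\,ds\wedge\lambda$ is a completion both for $\ker\lambda$ and for $\ker ds$. The changes of $G$ and $S$ in Steps 3 and 4 can be made by linear homotopies of these functions, which keep the rank condition on $\ker ds$. In Step 5 we have $\ker ds=\ker du$ near the non-Liouville points, and the linear homotopy from $v$ to $v'$ keeps the rank condition on $\ker du$. The form in (3) is a completion for $\ker du$.
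\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{ot}}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\F$ deforms into a contact structure $\xi$, then $T\F\cong\xi$ admits a complex structure. Conversely, a complex structure gives a nondegenerate form $\omega$, so it suffices to prove the last assertion. Let $c$ and $\Phi_0$ be as in Proposition~\ref{exist}, and let $\Phi\subset\Delta$ be a closed ball containing $\Phi_0$ in its interior.

\step{Seeds.}
Write $p=(I,u)$ for the action coordinates on $\C^n$, and put $\Gamma=\Phi\times\{c\}\subset(0,\infty)^n$. Choose a convex open set $U\supset\Gamma$ that is relatively compact in $(0,\infty)^n$, and a point $p_0\in U$. Let $\B\subset\C^n$ be a closed ball about the origin containing $\{p\in\overline U\}$ in its interior. Let $f\colon[0,3]\to[0,1]$ be $0$ near $[0,1]$ and $1$ on $[2,3]$. The \emph{seed} is the subset
\[
\bigl(\B\times[0,1]\bigr)\cup\bigl(\{p\in\overline U\}\times[0,3]\bigr)\subset\B\times[0,3],
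\]
with the form $\lambda_0=(p-f(z)p_0)\cdot d\theta$ on a neighborhood of it. The form $\dF\lambda_0$ is the standard symplectic form, and for $z\geq2$ the torus $\{p=p_0\}$ is exact. In a seed we use the shifted action coordinates $p-f(z)p_0$ and denote them again by $(I,u)$, so that $\lambda_0=\mu+u\,d\theta_n$.

For each $z$, the set of $r>0$ with $r\Gamma+f(z)p_0\subset U$ is an open interval. It contains $1-f(z)$ if $f(z)<1$, and it contains all small $r$ if $f(z)=1$. Choose a smooth function $r_0(z)$ with values in these intervals. If a point $(r,z)$ is close to the graph of $r_0$, or if $0<r\leq r_0(z)$ and $z\in(0,1)\cup(2,3)$, then the tori with $(I,u)\in r\Gamma$ lie in the interior of the seed.

A \emph{positive arc} is an arc positively transverse to $\F$. Cover $M$ by the lower halves of finitely many foliated charts. In the upper halves choose disjoint foliated boxes $Y_1,\dots,Y_k$, each identified with $\B\times[0,3]$, preserving orientations. From every point of $M$ there is then a positive arc ending just below the bottom face of some $Y_j$. Put a seed in each of these boxes.

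Take one more box $Y_0\cong\B\times[0,3]$, disjoint from the others. By Theorem~\ref{bem}, $S^{2n-1}$ has an overtwisted contact form $\alpha_S$ homotopic to the standard one as an almost contact structure. On a spherical shell $A_0=S^{2n-1}\times[0,1]\times[0,3]\subset Y_0$, let $\lambda_0=e^s\alpha_S$.

Let $A$ be the union of $A_0$ and the seeds. The boxes are contractible, and $d(e^s\alpha_S)$ is homotopic to the standard form on the shell. So after a homotopy of $\omega$ we have $\omega=\dF\lambda_0$ near $A$. Proposition~\ref{exist} now gives a form $\lambda$ and holes $H_1,\dots,H_N$.

\step{Joining the holes to the seeds.}
For each $i$ we choose a positive arc that starts on the axis $\{0\}\times J$ of $H_i$, above the support of $g$, and follows the axis out of the hole. If it is then in a box $Y_j$, we continue it vertically until it leaves that box. This avoids $A$, because a vertical segment going up from a point of $Y_j\setminus A$ never meets $A$. We then continue it to a point just below the bottom face of some seed.

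A positive arc whose endpoints lie outside a foliated box can be moved off the box: perturb it off the axis of the box, and push it radially outward in the leaves. In this way we move the last portion of each arc off all the boxes $Y_j$, and then move everything after the initial segment off all the holes. The holes are disjoint from $A$, so the arcs stay outside $A$.

Choose heights $1>z_1>\dots>z_N>0$. Extend the $i$th arc into the part $\B\times[0,1]$ of its seed, inside $\{u=0\}$, so that it ends along the axis $\{0\}\times[0,1]$ in a short segment about the height $z_i$ and otherwise misses this axis. By general position the arcs can be taken embedded and disjoint.

By Darboux's theorem with a parameter, and because the symplectic group is connected, the $i$th arc is the axis of a thin foliated tube in which $\lambda\equiv\mu+u\,d\theta_n$. We take the coordinates of the tube to agree with those of $H_i$ near the start, and with those of the seed near the end, up to a translation of $z$. The primitives implicit in the sign $\equiv$ can be matched. Indeed, on each of the two overlaps they differ by a function of $z$, and we can correct the primitive on the tube by a function of $z$. We use a single transverse coordinate $z$ on the hole, the tube and the seed, but continue to quote heights in the seed in its own coordinate.

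\step{The bands.}
Fix $i$, and let $R$ and $g$ be the data of $H_i$. Choose $C>\max(|g|/r)$, and a closed disk $D_1\subset(0,R)\times\Int J$ whose interior contains the projection of $\supp g$ to the $(r,z)$ half plane. Choose numbers $\tau_1<\dots<\tau_N$ close to $1$. In the half plane, consider the following path:
\begin{itemize}
\item it leaves the top of $D_1$ and runs, at heights in $J$, to a very small radius $r_*$;
\item it rises along $r=r_*$ through the heights of the tube, to the height $z_i$ in the seed;
\item it runs horizontally out to the graph of $\tau_ir_0$, and up this graph to the height $3-z_i$;
\item it runs horizontally back toward the axis $r=0$.
\end{itemize}
Let the path end at a disk $D_2$, contained in a thin horizontal strip about the height $3-z_i$ and close to the axis. Since the strip has infinite area, we can give $D_2$ the same area as $D_1$. We take $D_2$ so close to the axis that, over it, all points with $\hat I\in\Phi$ and $|u|\leq(C+2c+1)r$ lie in the seed. This is possible because $U-p_0$ is a neighborhood of $0$. Let $D$ be a thin disk neighborhood of the union of $D_1$, the path and $D_2$.

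Choose functions $u_-<cr<u_+$ on $D$ as follows. Near $D_1$ they are positive constants, with $u_+<2cR$ and $\beta=1$ near $u_+$. Near $D_2$ we have $u_-=-(C+1)r$ and $u_+=2cr$. Along the path both are close to $cr$, except for short transitions at its two ends. Map $T^n\times D\times\Phi\times[0,1]$ into $M$ by
\[
I=r\hat I,\qquad u=(1-s)u_-+su_+,
\]
keeping $\theta$ and $z$, and using the coordinates of the hole, the tube and the seed in turn. The form $\lambda$ pulls back, up to an exact form, to $\mu+rm\,d\theta_n$. Here $m=(u-\beta(u)g)/r$ in the hole, and $m=u/r$ elsewhere. Conditions (B1)--(B3) hold by construction, so this is a band. Its interior contains all the non-Liouville points of $H_i$.

The bands can be taken embedded, disjoint from each other and disjoint from $A_0$. The parts of the paths beyond the tubes are nested and disjoint within each seed. The closure of the corresponding part of the $i$th band meets $\{u=0\}\cap(\B\times[0,1])$ only on the axis near the height $z_i$, so it misses the other arcs. The remaining parts lie in the holes, or arbitrarily close to the arcs once $r_*$ is small.

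\step{The deformation.}
Add an exact form to $\lambda$ so that it equals $\mu+rm\,d\theta_n$ on each band and $e^s\alpha_S$ on $A_0$. Choose the defining form $\alpha$ to be $dz$, with $\eta=0$, on the bands and on $A_0$. Extend $\lambda$ to a 1--form on $M$ given by the same formulas on these sets. With the forms of Proposition~\ref{fill}, define
\[
\gamma_\epsilon=\begin{cases}
\kappa_\epsilon+t(\epsilon)\lambda_\epsilon&\text{on the bands},\\
\alpha+t(\epsilon)\lambda&\text{elsewhere}.
\end{cases}
\]
By (E1) we can choose $t(\epsilon)>0$, tending to zero with $\epsilon$, so that this family is smooth up to $\epsilon=0$ and $\gamma_0=\alpha$. For small $\epsilon>0$ the form $\gamma_\epsilon$ is contact on the bands by Proposition~\ref{fill}. It is contact elsewhere by \eqref{linear}, since $\lambda$ is Liouville on the closure of the complement of the bands. After reparametrizing, this is the required deformation.

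Outside the bands, the pairs $(\alpha+\tau t\lambda,\ d\lambda-\eta\wedge\lambda)$, $\tau\in[0,1]$, join the contact structure to $(T\F,\dF\lambda)$. They match the homotopies of Proposition~\ref{fill} inside the bands. Near the non-Liouville points $du$ is a positive multiple of $ds$. So the end of the combined homotopy is homotopic to the form in part (3) of Proposition~\ref{exist}, and hence to $\omega$.

On $A_0$ the contact structure is the kernel of $\alpha_S+t^{-1}e^{-s}dz$. The differential of $t^{-1}e^{-s}dz$ gives the rectangle $[0,1]\times[0,3]$ an area that tends to infinity as $t\to0$. The rectangle therefore contains an arbitrarily large standard disk, on which this 1--form differs from $\frac12(x\,dy-y\,dx)$ by an exact form $dh$. The exact term is removed by flowing along the Reeb field of $\alpha_S$ for time $-h$. By Theorem~\ref{cmp}, $\ker\gamma_\epsilon$ is overtwisted for small $\epsilon>0$.
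\end{proof}

\begin{proof}[Proof of Theorem~\ref{ot}]
Transport the conformal symplectic structure of $\xi$ along the given homotopy, to get a nondegenerate form $\omega$ on $T\F$. Theorem~\ref{main} deforms $\F$ into an overtwisted contact structure in the almost contact class of $\xi$. By Theorem~\ref{bem} this structure is isotopic to $\xi$, and we append the isotopy to the deformation. For the last statement, Thurston \cite{Thurston} proved that every hyperplane field on a closed manifold is homotopic to a smooth foliation. Meigniez \cite{Meigniez} proved that on a closed connected manifold of dimension at least four, this foliation can be chosen with all leaves dense.
\end{proof}

\section{Comments}

In dimension three, the product foliation of $S^2\times S^1$ has no contact approximation, and contact structures close to a taut foliation are tight \cite{ET}. Neither statement survives in higher dimensions, even for smooth deformations.

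\begin{cor}
Let $\Sigma$ be a closed connected almost complex manifold of real dimension at least four, such as $S^2\times S^2$, $\C P^n$ with $n\geq2$, or $S^6$. Then the product foliation of $\Sigma\times S^1$ can be $C^\infty$-deformed into an overtwisted contact structure.
\end{cor}

Gironella and Yu \cite{GY} prove that certain product foliations, including that of $S^2\times T^2\times S^1$, have no contact approximations compatible with their leafwise symplectic forms. There is no conflict with the corollary. Our deformations keep only the homotopy class of $\omega$. On the bands, the conformal symplectic structures of $\ker\gamma_\epsilon$ depend on the diffeomorphisms $\Psi_\epsilon$, whose derivatives are unbounded. Their result and the corollary together show that some control of this kind is necessary for such rigidity.

Theorems~\ref{bem} and~\ref{cmp} enter the proof of Theorem~\ref{main} only through the shell $A_0$. If the shell is omitted, the deformation is still obtained, with no use of the theory of overtwisted structures. The hypothesis $n\geq2$ is used for the ampleness of \eqref{even}, for the circle in Lemma~\ref{flatten}, and for the existence of the coordinate $r$. The argument therefore says nothing about 3--manifolds.

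Our construction gives no control of the isotopy class of a tight contact structure, so the following questions remain.

\begin{quest}
Is every tight contact structure on a closed manifold of dimension at least five a $C^\infty$-deformation of some smooth foliation?
\end{quest}

\begin{quest}
Is there a smooth foliation of a closed manifold of dimension at least five, with almost complex leaves, all of whose $C^\infty$-deformations are overtwisted?
\end{quest}

\end{document}
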